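\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,vmargin=3cm,hmargin=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\title{\textsc{Cheeger constants of hyperbolic surfaces\\ via a Gaussian cut}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Budzinski, Curien and Petri showed that a closed hyperbolic surface of large genus has Cheeger constant at most $2/\pi+o(1)$. We give a short proof of their theorem, which also lowers the constant to $1/\sqrt{2\pi}\approx 0.40$. The surface is cut along a level set of a finite sum of bump functions with Gaussian coefficients.
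\end{abstract}

\section{Introduction}

Write $|A|$ for the area of a subset $A$ of a closed hyperbolic surface $\cS$, and $|\partial A|$ for the length of its boundary. The \emph{Cheeger constant} of $\cS$ is the quantity
\[
h(\cS)=\inf\left\{\frac{|\partial A|}{|A|}\ :\ A\subset\cS,\ 0<|A|\leq \frac{|\cS|}{2}\right\}.
\]

\begin{theorem}\label{thm:main}
With $\mathcal{M}_g$ denoting the moduli space of closed hyperbolic surfaces of genus $g$,
\[
\limsup_{g\to\infty}\ \sup_{\cS\in\mathcal{M}_g}h(\cS)\ \leq\ \frac{1}{\sqrt{2\pi}}\ <\ \frac{2}{\pi}.
\]
\end{theorem}

The bound $2/\pi$ is the main result of Budzinski, Curien and Petri \cite{BCP}, and it separates large surfaces from the hyperbolic plane $\H$, for which $h(\H)=1$. Theirs is the only earlier proof we know of, and $2/\pi$ is the constant quoted in the recent survey \cite{MN}. The argument below uses nothing from \cite{BCP}. Its ingredients are the area of a hyperbolic disk, the coarea formula, and the independence of uncorrelated jointly Gaussian variables. A remark at the end improves the constant further, to $1/(2\sqrt2)\approx0.35$.

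\section{Context and idea of the proof}

This section explains where the construction comes from. The proof in Section~\ref{sec:proof} does not depend on it.

\subsection{Warm-up: regular graphs}

Bollob\'as \cite{Bol} and Alon \cite{Alon} bounded the Cheeger constants of large $d$-regular graphs by means of random colorings with two colors. One way to produce such a coloring is the random hyperplane method of Goemans and Williamson \cite{GW}. Attach a unit vector $u(x)\in\R^N$ to each vertex $x$, draw a standard Gaussian vector $\xi\in\R^N$, and color $x$ according to the sign of $\langle \xi,u(x)\rangle$. If neighbors carry close vectors, then few edges are cut. If distant vertices carry orthogonal vectors, then the two colors occur in nearly equal proportions.

Lyons \cite[Theorem 4.1]{Lyons} used a coloring of this type, based on the Gaussian waves of Cs\'oka, Gerencs\'er, Harangi and Vir\'ag \cite{CGHV}. His bound on bisections implies that $d$-regular graphs of large girth have Cheeger constant at most $\frac d\pi\arccos\frac{2\sqrt{d-1}}{d}+o(1)$. Our proof is a continuous counterpart of his, with no assumption playing the role of large girth.

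\subsection{Back to surfaces}

Brooks and \.Zuk \cite{BZ} brought random colorings to Riemann surfaces. In \cite{BCP}, the cells of a sparse Poisson--Voronoi tessellation are colored independently. Most of the work there goes into the length of the cell boundaries, which requires Dirichlet domains, a lemma on intersections of thin annuli, hyperbolic trigonometry and an inequality of Fejes T\'oth. The balance between the colors is obtained separately, from the collar lemma and a lower bound on $h(\cS)$.

In the language above, that coloring corresponds to a map $u$ equal to a different basis vector on each cell. We let $u$ vary slowly instead of jumping. Its coordinates are essentially the functions $e^{-a\,d(x,p_i)}$, normalized, where the $p_i$ form a net of $\cS$. Such a function has gradient at most $a$ times its value, whatever the geometry of $\cS$. Moreover, at most $O(e^r)$ points of the net lie within distance $r$ of $x$, so for $a>1/2$ the distant ones contribute little to the Euclidean norm and can be discarded.

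These functions are classical. Brooks \cite{Brooks} used them to bound the bottom of the spectrum by the volume growth, and Besson, Courtois and Gallot \cite{BCG} used them to map manifolds into the unit sphere of a Hilbert space. Lemma~\ref{lem:map} is a truncated, finite-dimensional variant of the latter construction, and Lemma~\ref{lem:perimeter} is the usual computation behind the Kac--Rice formula.

\section{Proof}\label{sec:proof}

\subsection{Preliminaries}

\paragraph{Areas.} A surface $\cS\in\mathcal M_g$ has area $4\pi(g-1)$. A disk of radius $r$ in $\H$ has area
\[
V(r)=2\pi(\cosh r-1)\leq \pi e^{r},\qquad\text{and}\qquad V(1)\geq\pi .
\]
The covering map $\H\to\cS$ does not increase distances, and it sends disks onto balls of the same radius. In particular, balls of radius $r$ in $\cS$ have area at most $V(r)$.

\paragraph{Lipschitz functions.} Length means one-dimensional Hausdorff measure. (It is classical that allowing only smooth boundaries gives the same value of $h$.) A Lipschitz function $f:\cS\to\R$ is differentiable almost everywhere and satisfies the coarea formula \cite[3.1.6 and 3.2.11]{Fed}: for every $\eps>0$,
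\begin{equation}\label{eq:coarea}
\int_{-\eps}^{\eps}\mathrm{length}\{f=t\}\,\dd t=\int_{\cS}\mathbf 1_{\{|f(x)|<\eps\}}\,|\nabla f(x)|\,\dd x .
\end{equation}
We write $\|\cdot\|$ for the Euclidean norm of $\R^N$. For a Lipschitz map $u=(u_1,\dots,u_N):\cS\to\R^N$ we set $\|\dd u\|^2=\sum_i|\nabla u_i|^2$.

\subsection{The random function}

\begin{lemma}[A slowly varying map]\label{lem:map}
For every $s>1/2$ there is $R>0$, depending only on $s$, such that every closed hyperbolic surface $\cS$ has a Lipschitz map $u$ into the unit sphere of some $\R^N$ with
\[
\|\dd u\|\leq s\ \text{ almost everywhere}\qquad\text{and}\qquad\langle u(x),u(y)\rangle=0\ \text{ whenever } d(x,y)\geq 2R .
\]
\end{lemma}

\begin{proof}
Let $p_1,\dots,p_N$ be a maximal family of points of $\cS$ at mutual distances at least $2$. Fix $a\in(1/2,s)$ and, for $R>2$, define $v:\cS\to\R^N$ by
\[
v_i(x)=\max\left(e^{a(R-d(x,p_i))}-1,\ 0\right).
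\]
By maximality, every $x$ is within distance $2$ of some $p_i$, so $\|v(x)\|\geq e^{a(R-2)}-1>0$. Hence $u=v/\|v\|$ is a Lipschitz map into the unit sphere. If $d(x,y)\geq2R$, then $v_i(x)v_i(y)=0$ for all $i$, which gives the orthogonality.

Let $n(x)$ be the number of points $p_i$ with $d(x,p_i)\leq R$. Fix a lift of $x$ to $\H$, and lift each of these points to within distance $R$ of it. The lifts are at mutual distances at least $2$, so the open unit disks around them are disjoint, and they all lie in a disk of radius $R+1$. Therefore
\[
n(x)\leq V(R+1)/V(1)\leq e^{R+1}.
\]
Since $d(\cdot,p_i)$ is $1$-Lipschitz, we have $|\nabla v_i|\leq a\left(v_i+\mathbf 1_{\{d(\cdot,p_i)\leq R\}}\right)$ almost everywhere. The triangle inequality in $\R^N$ then gives $\|\dd v\|\leq a\left(\|v\|+\sqrt{n}\right)$. Finally, $\dd u$ is $\dd v/\|v\|$ followed by the orthogonal projection onto $v^\perp$, so almost everywhere
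\[
\|\dd u\|\leq\frac{\|\dd v\|}{\|v\|}\leq a\left(1+\frac{e^{(R+1)/2}}{e^{a(R-2)}-1}\right).
\]
The right-hand side does not depend on $\cS$. It tends to $a<s$ as $R\to\infty$, because $a>1/2$, so any large enough $R$ works.
\end{proof}

From now on we fix $s>1/2$ and $\cS\in\mathcal M_g$, and take $R$ and $u$ from Lemma~\ref{lem:map}. With $\xi_1,\dots,\xi_N$ independent standard Gaussian variables, we put
\[
f(x)=\sum_{i=1}^N\xi_i\,u_i(x).
\]
This is a random Lipschitz function with covariance $\E[f(x)f(y)]=\langle u(x),u(y)\rangle$. Thus each $f(x)$ is a standard Gaussian variable, and $f(x)$ and $f(y)$ are independent when $d(x,y)\geq 2R$. For $\eps>0$, let
\[
A_+=\{f>\eps\},\qquad A_-=\{f<-\eps\},\qquad q_\eps=\P(\xi_1>\eps).
\]

\subsection{Area estimate}

\begin{lemma}[Both sides are large]\label{lem:area}
We have $\ \E\left[\min(|A_+|,|A_-|)\right]\geq q_\eps|\cS|-\sqrt{V(2R)\,|\cS|}$.
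\end{lemma}

\begin{proof}
Both areas have mean $m=q_\eps|\cS|$. The covariance of $\mathbf 1_{\{x\in A_\pm\}}$ and $\mathbf 1_{\{y\in A_\pm\}}$ is at most $1/4$, and it vanishes when $d(x,y)\geq2R$. Integrating over $x$ and $y$ gives $\mathrm{Var}(|A_\pm|)\leq\frac14V(2R)|\cS|$. It remains to take expectations in
\[
\min(|A_+|,|A_-|)\geq m-\big||A_+|-m\big|-\big||A_-|-m\big|,
\]
bounding the mean of each deviation by the square root of the variance.
\end{proof}

\subsection{Perimeter estimate}

\begin{lemma}[Level sets are short]\label{lem:perimeter}
We have $\displaystyle\ \E\left[\frac1{2\eps}\int_{-\eps}^{\eps}\mathrm{length}\{f=t\}\,\dd t\right]\leq\frac{s}{\sqrt{2\pi}}\,|\cS|$.
\end{lemma}

\begin{proof}
Let $x$ be a point at which $u$ is differentiable and $\|\dd u\|\leq s$. The pair $(f(x),\nabla f(x))$ is a centered Gaussian vector, and since $\|u\|$ is constant,
\[
\E[f(x)\nabla f(x)]=\sum_i u_i(x)\nabla u_i(x)=\tfrac12\nabla\|u\|^2(x)=0 .
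\]
So $f(x)$ and $\nabla f(x)$ are independent. We also have $\P(|f(x)|<\eps)\leq 2\eps/\sqrt{2\pi}$ and
\begin{equation}\label{eq:gradient}
\E|\nabla f(x)|\leq\left(\E|\nabla f(x)|^2\right)^{1/2}=\|\dd u(x)\|\leq s .
\end{equation}
The integrand on the right of \eqref{eq:coarea} therefore has mean at most $2\eps s/\sqrt{2\pi}$ for almost every $x$, and Fubini's theorem concludes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $t\in(-\eps,\eps)$. The open sets $\{f>t\}\supset A_+$ and $\{f<t\}\supset A_-$ are disjoint, so one of them has area at most $|\cS|/2$. Both have their boundary inside $\{f=t\}$. By the definition of $h(\cS)$,
\[
h(\cS)\,\min(|A_+|,|A_-|)\leq\mathrm{length}\{f=t\}.
\]
Average over $t$, take expectations and divide by $|\cS|$. Lemmas~\ref{lem:area} and~\ref{lem:perimeter} give
\[
h(\cS)\left(q_\eps-\sqrt{V(2R)/|\cS|}\right)\leq\frac{s}{\sqrt{2\pi}} .
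\]
As $\eps\to0$ we have $q_\eps\to1/2$. Since $V(2R)/|\cS|\leq e^{2R}/(4(g-1))$, every $\cS\in\mathcal M_g$ satisfies
\[
h(\cS)\left(1-\frac{e^{R}}{\sqrt{g-1}}\right)\leq\frac{2s}{\sqrt{2\pi}} .
\]
The radius $R$ depends only on $s$, so the theorem follows by letting $g\to\infty$ and then $s\to1/2$. \qed

\begin{remark}
A better constant comes from sharpening \eqref{eq:gradient}. Let $e$ be a uniform unit vector of $T_x\cS$, independent of the $\xi_i$. For every $w\in T_x\cS$ we have $\E|\langle w,e\rangle|=\frac2\pi|w|$ and $\E\langle w,e\rangle^2=\frac12|w|^2$. Given $e$, the variable $\langle\nabla f(x),e\rangle$ is a centered Gaussian with variance $\sigma_e^2=\sum_i\langle\nabla u_i(x),e\rangle^2$, and $\E[\sigma_e^2]\leq s^2/2$. Hence
\[
\E|\nabla f(x)|=\frac\pi2\,\E\big|\langle\nabla f(x),e\rangle\big|=\frac\pi2\sqrt{\frac2\pi}\ \E[\sigma_e]\leq\frac{\sqrt\pi}{2}\,s .
\]
With this in place of \eqref{eq:gradient}, the same proof gives $\limsup_{g\to\infty}\sup_{\cS\in\mathcal M_g}h(\cS)\leq\frac1{2\sqrt2}$.
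\end{remark}

\begin{thebibliography}{99}

\bibitem{Alon} N.~Alon, \emph{On the edge-expansion of graphs}, Combin. Probab. Comput. 6 (1997), 145--152.

\bibitem{BCG} G.~Besson, G.~Courtois and S.~Gallot, \emph{Volume et entropie minimale des espaces localement sym\'etriques}, Invent. Math. 103 (1991), 417--445.

\bibitem{Bol} B.~Bollob\'as, \emph{The isoperimetric number of random regular graphs}, European J. Combin. 9 (1988), 241--244.

\bibitem{Brooks} R.~Brooks, \emph{A relation between growth and the spectrum of the Laplacian}, Math. Z. 178 (1981), 501--508.

\bibitem{BZ} R.~Brooks and A.~\.Zuk, \emph{On the asymptotic isoperimetric constants for Riemann surfaces and graphs}, J. Differential Geom. 62 (2002), 49--78.

\bibitem{BCP} T.~Budzinski, N.~Curien and B.~Petri, \emph{On Cheeger constants of hyperbolic surfaces}, Invent. Math. (2025), 511--530; arXiv:2207.00469.

\bibitem{CGHV} E.~Cs\'oka, B.~Gerencs\'er, V.~Harangi and B.~Vir\'ag, \emph{Invariant Gaussian processes and independent sets on regular graphs of large girth}, Random Structures Algorithms 47 (2015), 284--303.

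\bibitem{Fed} H.~Federer, \emph{Geometric Measure Theory}, Springer, 1969.

\bibitem{GW} M.~X.~Goemans and D.~P.~Williamson, \emph{Improved approximation algorithms for maximum cut and satisfiability problems using semidefinite programming}, J. ACM 42 (1995), 1115--1145.

\bibitem{Lyons} R.~Lyons, \emph{Factors of IID on trees}, Combin. Probab. Comput. 26 (2017), 285--300; arXiv:1401.4197.

\bibitem{MN} L.~Monk and F.~Naud, \emph{Spectral gaps on large hyperbolic surfaces}, arXiv:2601.13988 (2026).

\end{thebibliography}

\end{document}
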